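\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Lip}{Lip}

\title{Supercalibrations and the Sharp Rectifiable Reifenberg Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A set in $\R^n$ that is close to a $k$-plane at all points and scales may have dimension larger than $k$. Edelen, Naber and Valtorta showed that it is rectifiable, with measure bounds, if the approximating planes are uniformly positive for an almost calibration. Bertolini, Preti and Valtorta extended this to sets with holes.

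We find the necessary and sufficient condition. Let $P$ be any compact family of $k$-planes. The sets well approximated by planes of $P$, with or without holes, are all rectifiable if and only if $P$ carries a \emph{supercalibration}: a positive function with $F''+F\le 0$ along every rank-one rotation. We also find the optimal constant in the measure bound.

The conclusion cannot be strengthened to a bi-Lipschitz parametrization, even for surfaces in $\C^2$ approximated by complex lines. The same construction gives chord-arc hypersurfaces with arbitrarily small constant and no bi-Lipschitz parametrization, which answers a question of Semmes in the negative.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $1\le k<n$ and let $S\subseteq\R^n$ be closed. The flatness of $S$ in a ball is usually measured by one of the numbers
\[
\theta(x,r)=r^{-1}\inf_L d_H\big(S\cap B_r(x),L\cap B_r(x)\big),\qquad
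\beta_\infty(x,r)=r^{-1}\inf_L\sup_{y\in S\cap B_r(x)}\dist(y,L),
\]
where $L$ runs over affine $k$-planes. The second allows $S$ to have holes. Reifenberg \cite{Re} proved that $S$ is locally a topological disk if $\theta$ is uniformly small. Snowflakes show that such a disk need not have finite $k$-dimensional measure.

One way to recover finite measure is to ask that the flatness be square summable over scales. Pointwise conditions of this kind give bi-Lipschitz parametrizations \cite{To,DT}, and integrated ones give rectifiability and measure bounds \cite{NV,ENVq}. Edelen, Naber and Valtorta \cite{ENV} found a second way, which is to restrict the \emph{directions} of the planes. They call a $k$-form $\Omega$ an $\eps$-calibration if it is within $\eps$ of a constant form and $\Omega[L]\le1+\eps$ for all oriented $k$-planes $L$. They prove that a sufficiently flat Reifenberg set whose planes satisfy $\Omega[L]>\alpha>2\eps$ is rectifiable and Ahlfors regular. Bertolini, Preti and Valtorta \cite{BPV} obtained rectifiability and an upper measure bound from the one-sided version of this hypothesis.

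These results leave two questions. Exactly which restrictions on the planes force rectifiability? And does positivity, like summability, lead to a bi-Lipschitz parametrization? We answer both. Let $G$ be the Grassmannian of unoriented $k$-dimensional subspaces of $\R^n$, with the distance $d(L,L')=\|\pi_L-\pi_{L'}\|$. This is the sine of the largest principal angle. Throughout, $P\subseteq G$ is compact and nonempty.

\begin{definition}[Flatness with respect to $P$]
A closed set $S$ is \emph{$(P,\delta)$-flat} in an open set $O$ if for all $x\in S$ and $B_r(x)\subseteq O$ there is $L_{x,r}\in P$ with
\[
S\cap B_r(x)\subseteq B_{\delta r}(x+L_{x,r}).
\]
It is \emph{$(P,\delta)$-Reifenberg} if the planes can be chosen so that also $(x+L_{x,r})\cap B_r(x)\subseteq B_{\delta r}(S)$. When $O$ is not mentioned, $O=\R^n$.
\end{definition}

A \emph{rotation} is a curve in $G$ of the form
\[
L(t)=W\oplus\R(\cos t\,e+\sin t\,\nu),
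\]
where $W$ is a $(k-1)$-dimensional subspace and $e,\nu\in W^\perp$ are orthonormal.

\begin{definition}[Supercalibration]
A \emph{supercalibration} for $P$ is a smooth function $F>0$ on an open neighborhood $U$ of $P$ such that, for every rotation,
\begin{equation}\label{e:super}
\frac{d^2}{dt^2}F(L(t))+F(L(t))\le0\qquad\text{whenever }L(t)\in U.
\end{equation}
We set $A(P)=\inf_F\big(\max_PF/\min_PF\big)$, and $A(P)=\infty$ if there is no such $F$.
\end{definition}

\begin{remark}\label{r:forms}
If $\Omega$ is a constant $k$-form, then $\Omega[L(t)]$ is a combination of $\cos t$ and $\sin t$. So $F=|\Omega|$ satisfies \eqref{e:super} with equality wherever it is nonzero.
\end{remark}

Our main result says that $A(P)$ is the best Ahlfors constant, whether it is finite or not.

\begin{theorem}[Sharp Rectifiable Reifenberg]\label{t:main}
Let $P\subseteq G$ be compact and nonempty.
\begin{enumerate}
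\item If $A(P)<\infty$, then for each $\eps>0$ there is $\delta(P,\eps)>0$ with the following property. If $S$ is $(P,\delta)$-flat in $B_2$, then $S\cap B_2$ is $k$-rectifiable, and for all $x\in S$ with $B_{2r}(x)\subseteq B_2$,
\[
\cH^k(S\cap B_r(x))\le\big(A(P)+\eps\big)\,\omega_kr^k.
\]
\item For all $\delta>0$ and $A<A(P)$ there is a $(P,\delta)$-Reifenberg set $S\ni0$ with $\cH^k(S\cap B_1)>A\omega_k$.
\item If $A(P)=\infty$, then for each $\delta>0$ there is a $(P,\delta)$-Reifenberg set $S$ such that $S\cap B_1$ has Hausdorff dimension greater than $k$.
\end{enumerate}
\end{theorem}

\begin{remark}
Part (1) allows holes, while the examples in (2) and (3) have none. So holes affect neither the admissible families $P$ nor the optimal constant. For Reifenberg sets one also has the usual lower density bound $1-C(n)\delta$, which does not involve $P$.
\end{remark}

The second question has a negative answer, even when the planes are exactly calibrated.

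\begin{theorem}[No Bi-Lipschitz Parametrization]\label{t:bilip}
Let $\delta>0$, and suppose that either
\begin{enumerate}
\item[(a)] $k=2$, $\R^n=\C^2$ and $P$ is the family of complex lines, or
\item[(b)] $k\ge2$, $n=k+1$ and $P=G$.
\end{enumerate}
Then there is a $(P,\delta)$-Reifenberg set $S\ni0$ with
\begin{equation}\label{e:density}
\cH^k(S\cap B_r(x))\le(1+\delta)\,\omega_kr^k\qquad\text{for all }x\in S,\ r>0,
\end{equation}
such that no neighborhood of $0$ in $S$ has a bi-Lipschitz embedding into $\R^k$.

Moreover, $S$ is the Hausdorff limit of smooth connected submanifolds $M_j$ which agree with a fixed plane outside a fixed compact set, are $(P,\delta)$-Reifenberg, and satisfy \eqref{e:density}. The least bi-Lipschitz constant of a homeomorphism $\R^k\to M_j$ tends to infinity with $j$.
\end{theorem}

\begin{remark}
If $k=1$ or $k=n-1$, every constant $k$-form is simple. Uniform positivity then keeps the chords of $S$ away from the kernel of the form, so $S$ lies locally in a Lipschitz graph. Thus (a) has the lowest possible dimensions for a calibrated example. We do not classify the families $P$ for which bi-Lipschitz parametrizations exist.
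\end{remark}

Here is an outline. The proofs in \cite{ENV,BPV} rest on Stokes' theorem, which is not available for a general $F$. We use instead that \eqref{e:super} is a Legendre--Hadamard condition. By Van Hove's Fourier argument \cite{VH}, a flat cube has more $F$-weighted area than any graph of small slope with the same boundary. We run a stopping time argument, in the spirit of \cite{DS} and with the treatment of lower-dimensional pieces from \cite{NV,BPV}. Each time the planes tilt, the weighted area drops by a definite factor, and this pays for all the errors.

The converse uses the duality between rank-one concave functions and laminates, familiar from the calculus of variations \cite{Pe}. We realize laminates by Reifenberg surfaces. See \cite{BI,DLY} for surfaces with prescribed tangent planes when no flatness is required.

The obstruction in Theorem \ref{t:bilip} is due to Bishop \cite{Bi}. He used it to construct an $A_1$ weight not comparable to any quasiconformal Jacobian, and an Ahlfors regular, linearly locally connected surface that is not bi-Lipschitz to the plane. His observation is that a path in the plane can avoid small, well separated holes at a cost in length much smaller than their density. We realize this obstruction on flat surfaces of density close to one, in every dimension $k\geq 2$, and under the constraint of a calibration. We follow the growth of stretching from scale to scale as in \cite{BK,McM}.

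\subsection{Examples and Applications}

\subsubsection{Almost Calibrations}

Let $\Omega_0$ be a constant form with $m=\max_G|\Omega_0|$, and let $P=\{|\Omega_0|\ge a\}$ with $0<a\le m$. Then
\begin{equation}\label{e:calib}
A(P)=m/a.
\end{equation}
Indeed, Remark \ref{r:forms} gives $A(P)\le m/a$. Conversely, take a rotation with $\Omega_0[L(0)]=m$, so that $\Omega_0[L(t)]=m\cos t$. Let $\cos t_0=a/m$. For a supercalibration $F$, the function $p(t)=F(L(t))+F(L(-t))$ satisfies $p'(0)=0$ and $(p'\cos t+p\sin t)'\le0$ on $[0,t_0]$. Hence $p/\cos t$ is nonincreasing there, and $\min_PF\le\cos t_0\max_PF$. The same argument shows that $A(P)=\infty$ whenever $P$ contains a whole rotation.

\begin{corollary}[Almost Calibrations]
Let $\Omega$ be an $\eps$-calibration, let $\eps<\alpha<1$ and let $\eps'>0$. There is $\delta(n,\alpha-\eps,\eps')>0$ such that the following holds. Suppose $S$ is $(G,\delta)$-flat in $B_2$, with planes that can be oriented so that $\Omega[L_{x,r}]>\alpha$. Then $S\cap B_2$ is $k$-rectifiable, and for $x\in S$ with $B_{2r}(x)\subseteq B_2$,
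\[
\frac{\cH^k(S\cap B_r(x))}{\omega_kr^k}\le\frac{1+2\eps}{\alpha-\eps}+\eps'.
\]
\end{corollary}

To see this, use \eqref{e:calib} with $a=\alpha-\eps$ and $m\le1+2\eps$. The constants in Section \ref{s:upper} are uniform over the functions $|\Omega_0|/a$ that arise. This recovers the rectifiability and upper bounds of \cite{ENV,BPV} in a larger range of $\alpha$. It also gives an explicit constant for sets with holes, which is optimal when $\eps=0$.

\subsubsection{Families Without a Calibration}

\begin{corollary}[Families Transverse to Rotations]
Let $P\subseteq G$ be a compact smooth submanifold without boundary, to which no rotation is tangent. Then $A(P)=1$. Thus $(P,\delta)$-flat sets are rectifiable for small $\delta$, and their Ahlfors constant tends to $1$ as $\delta\to0$.
\end{corollary}

\begin{proof}
Let $F=1-K\dist(\cdot,P)^2$, using a Riemannian distance on $G$. If $L(0)\in P$, then $(F\circ L)''(0)=-2K|v|^2$, where $v$ is the component of $L'(0)$ normal to $P$. By compactness $|v|$ is bounded below. So for large $K$ the inequality \eqref{e:super} is strict on $P$, and hence holds near $P$.
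\end{proof}

\begin{example}
In $\R^4$ let $P$ be the loop of planes spanned by $\cos2t\,e_1+\sin2t\,e_2$ and $\cos t\,e_3+\sin t\,e_4$, for $0\le t\le\pi$. Its tangent vectors, as maps $L\to L^\perp$, have rank two, whereas those of a rotation have rank one. So $A(P)=1$. But going once around the loop reverses orientation, so every constant $2$-form vanishes somewhere on $P$. This family is therefore outside the scope of \cite{ENV,BPV}.
\end{example}

\subsubsection{Chord-Arc Surfaces with Small Constant}

Let $M\subset\R^{k+1}$ be a smooth connected hypersurface through infinity. Let $\mathbf n$ be its unit normal and $\mathbf n_{x,r}$ the mean of $\mathbf n$ on $M\cap B_r(x)$. Following Semmes \cite{Se}, $M$ is \emph{chord-arc with constant $\gamma$} if $\|\mathbf n\|_{BMO}\le\gamma$ and $|\langle y-x,\mathbf n_{x,r}\rangle|\le\gamma r$ for all $x\in M$ and $y\in M\cap B_r(x)$. He asked whether, for small $\gamma$, these surfaces have bi-Lipschitz parametrizations with uniform bounds. This is Question 7 of Heinonen and Semmes \cite{HS}, and the survey \cite{DPT} lists it as open.

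\begin{corollary}[Chord-Arc Surfaces]
For all $k\ge2$, $\gamma>0$ and $K\geq 1$, there is a smooth chord-arc surface in $\R^{k+1}$ with constant $\gamma$ that is not $K$-bi-Lipschitz to $\R^k$.
\end{corollary}

\begin{proof}
Let $M=M_j$ be as in Theorem \ref{t:bilip}(b), with $\delta$ small and $j$ large. We recall the standard argument that $M$ is chord-arc (see \cite{KT,Je}). The two sides of the slab $B_{\delta r}(x+L_{x,r})$ in $B_r(x)$ lie in different components of $\R^{k+1}\setminus M$. This is clear for large $r$, and by flatness it passes from $r$ to $r/2$. The divergence theorem now gives
\[
\int_{M\cap B_r(x)}\langle\mathbf n,N\rangle\ge(1-C\delta)\omega_kr^k
\]
for a unit normal $N$ of $L_{x,r}$. With \eqref{e:density}, the mean of $|\mathbf n-N|^2$ on $M\cap B_r(x)$ is at most $C\delta$. So $M$ is chord-arc with constant $C\sqrt\delta$.
\end{proof}

\section{Proof of Theorem \ref{t:main}: the Measure Estimate}\label{s:upper}

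Fix $\eps>0$ and a supercalibration with $\max_PF/\min_PF<A:=A(P)+\eps/2$. Subtract a small positive constant from $F$, rescale it, and shrink $U$. We may then assume that $1\le F\le A$ on $P$ and that, for some $\gamma>0$,
\begin{equation}\label{e:strict}
(F\circ L)''+F\circ L\le-\gamma
\end{equation}
along all rotations in $U$. In this section the constants $C,c>0$ depend only on $n,A,\gamma$, the radius of a neighborhood of $P$ compactly contained in $U$, and the $C^3$ norm of $F$ there.

\subsection{An Inequality for Graphs of Small Slope}

For a linear map $X:L\to L^\perp$, let $L_X$ be its graph and let $J(X)=\det(I+X^TX)^{1/2}$. We write $\|X\|$ for the operator norm, $|X|$ for the Euclidean norm, and $|Q|$ for the $k$-dimensional measure of a set $Q$.

\begin{lemma}\label{l:vanhove}
Let $L\in P$, and let $u:L\to L^\perp$ be Lipschitz, with $\Lip u\le c$ and support in a cube $Q$. Then
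\[
\int_Q\Big(F(L_{Du})J(Du)+\frac\gamma4|Du|^2\Big)\le F(L)\,|Q|.
\]
\end{lemma}

\begin{proof}
Let $\phi(X)=F(L_X)J(X)$, and let $q$ be the quadratic form $D^2\phi(0)$. For unit vectors $e\in L$ and $\nu\in L^\perp$ we have $\phi(t\,\nu\otimes e)=F(L(\arctan t))\sqrt{1+t^2}$, where $L(\cdot)$ is a rotation. So \eqref{e:strict} gives $q(\nu\otimes e)\le-\gamma$. The real and imaginary parts of $\widehat{Du}(\xi)=i\hat u(\xi)\otimes\xi$ have rank at most one. Hence $\int q(Du)\le-\gamma\int|Du|^2$ by Plancherel's theorem. Since $\int Du=0$, Taylor's formula gives
\[
\int_Q\phi(Du)\le F(L)|Q|-\frac\gamma2\int|Du|^2+C\int|Du|^3.
\]
The last term is at most $\frac\gamma4\int|Du|^2$ when $\Lip u$ is small.
\end{proof}

\subsection{The Covering Lemma}

Let $\eta>0$ be small, and set
\[
\sigma=\eta^3,\qquad\kappa=\eta^8,\qquad\delta=\eta^{16}.
\]
A \emph{box} of side $\ell$ parallel to $L\in P$ is a translate $R$ of $Q\times\{w\in L^\perp:|w|\le\kappa\ell\}$, where $Q\subset L$ is a closed cube of side $\ell$. Its \emph{mass} is $m(R)=F(L)\ell^k$.

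\begin{lemma}\label{l:cover}
Let $E$ be compact. Suppose that for all $y\in E$ and $t\le r$ there is $L_{y,t}\in P$ with $E\cap B_t(y)\subseteq B_{\delta t}(y+L_{y,t})$. Let $R$ be a box of side $\ell\le r/C$. If $\eta\leq c$, then $E\cap R$ is covered by a Borel subset $E_0$ of a Lipschitz graph and countably many boxes $R_i$ of side at most $\ell/2$, with
\begin{equation}\label{e:cover}
(1-C\eta)\,\cH^k(E_0)+(1+c\eta^2)\sum_im(R_i)\le m(R).
\end{equation}
\end{lemma}

\begin{proof}
Replace $E$ by $E\cap R$. After scaling and translating, $R$ is centered on the cube $Q_0=[0,1]^k\subset L$. Write $y=(y',y'')\in L\times L^\perp$ and $E(Q)=\{y\in E:y'\in Q\}$.

Call a closed dyadic cube $Q\subseteq Q_0$ \emph{thin} if the projection of $E(Q)$ to $L$ lies within $\sigma\ell(Q)$ of an affine $(k-1)$-plane of $L$. Otherwise call it \emph{thick}. If $Q$ is thick and $b$ is an affine map on $L$, then
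\begin{equation}\label{e:thick}
|b(y')|\le t\,\ell(Q)\ \text{ for all }y\in E(Q)\quad\Longrightarrow\quad\|Db\|\le t/\sigma.
\end{equation}
Indeed, if some component of $b$ had a larger gradient, it would confine the projection of $E(Q)$ to a slab of half-width less than $\sigma\ell(Q)$.

\smallskip
\emph{Step 1: stopping.} We examine dyadic cubes, starting with $Q_0$. If the examined cube $Q$ is thin, we put it in a family $\mathcal B$ and stop. If it is thick, we \emph{label} it with an affine map $a_Q:L\to L^\perp$ whose graph is parallel to some $L_Q\in P$, such that
\begin{equation}\label{e:label}
\|Da_Q\|\le2\eta,\qquad|y''-a_Q(y')|\le\kappa\,\ell(Q)\ \text{ for }y\in E(3Q).
\end{equation}
If $\|Da_Q\|\ge\eta$, we put $Q$ in a family $\mathcal T$ and stop. Otherwise we examine its children.

We check that labels exist. For $Q_0$ take $a_{Q_0}=0$. Let $Q$ be an examined thick cube with parent $\hat Q$. By \eqref{e:label} for $\hat Q$ we have $\diam E(3Q)\le C\ell(Q)$. Pick $x\in E(Q)$. The hypothesis gives $L_Q\in P$ such that $E(3Q)$ lies within $C\delta\ell(Q)$ of $x+L_Q$.

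For a unit vector $\nu\perp L_Q$, apply \eqref{e:thick} with $t=3\kappa$ to $b(p)=\nu\cdot\big((p,a_{\hat Q}(p))-x\big)$. This shows that $d(L_Q,L_{\hat Q})\le3\kappa/\sigma$. So $x+L_Q$ is the graph of an affine map $a_Q$ with $\|Da_Q\|\le\eta+C\kappa/\sigma\le2\eta$. It satisfies \eqref{e:label}, and more precisely
\begin{equation}\label{e:precise}
|y''-a_Q(y')|\le C\delta\,\ell(Q)\qquad\text{for }y\in E(Q).
\end{equation}

Let $E_0$ be the set of $y\in E$ such that $y'$ lies in no cube of $\mathcal B\cup\mathcal T$, and let $E_0'$ be its projection. Both sets are Borel. Every dyadic cube that meets $E_0'$ is labelled, so by \eqref{e:label} the projection is injective on $E_0$.

\smallskip
\emph{Step 2: a Lipschitz graph.} Define $u(y')=y''$ for $y\in E_0$. Define $u=a_Q$ on $(1-\sigma)Q$ for $Q\in\mathcal T$, and $u=0$ outside $(1+\sigma)Q_0$. We claim that $u$ is $3\eta$-Lipschitz on this domain.

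Let $Q$ be labelled, and let $Q'$ be either its parent or a labelled cube of the same size touching it. Then $Q\subseteq3Q'$, so \eqref{e:label} and \eqref{e:thick} give
\begin{equation}\label{e:compare}
|a_Q-a_{Q'}|\le\kappa'\ell(Q)\ \text{ on }Q,\qquad\text{where }\kappa'=C\kappa/\sigma=C\eta^5.
\end{equation}
For $p\in Q_0$ in the domain of $u$, put $t(p)=\ell(Q)$ if $p\in(1-\sigma)Q$ with $Q\in\mathcal T$, and $t(p)=0$ if $p\in E_0'$. For each dyadic length $t\ge t(p)$ there is a labelled cube $Q_t(p)\ni p$ of side $t$ with
\begin{equation}\label{e:near}
|u(p)-a_{Q_t(p)}(p)|\le\kappa't.
\end{equation}
This follows from \eqref{e:label} if $p\in E_0'$, and otherwise by summing \eqref{e:compare} over ancestors.

Take two such points $p,\tilde p$ at distance $d>0$. If they lie in the same cube $(1-\sigma)Q$, the claim is clear. If not, then $d\ge\frac\sigma2\max(t(p),t(\tilde p))$. Let $t$ be the least dyadic length with $t\ge\min(1,2d/\sigma)$. Then $\max(t(p),t(\tilde p))\le t\le4d/\sigma$, and the cubes $Q_t(p)$ and $Q_t(\tilde p)$ coincide or touch. By \eqref{e:compare} and \eqref{e:near},
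\[
|u(p)-u(\tilde p)|\le2\eta d+3\kappa't\le3\eta d.
\]
Finally, \eqref{e:near} with $t=1$ gives $|u(p)|\le\kappa'$, while $p$ is at distance at least $\sigma/2$ from the complement of $(1+\sigma)Q_0$. This proves the claim. Extend $u$ to $L$ by Kirszbraun's theorem.

\smallskip
\emph{Step 3: the gain.} Apply Lemma \ref{l:vanhove} on $(1+\sigma)Q_0$. The integrand is almost everywhere at least $(1-C\eta)J(Du)\ge\frac12$. On $(1-\sigma)Q$ with $Q\in\mathcal T$, it is at least $(1+c\eta^2)F(L_Q)J(Da_Q)$, because $\|Da_Q\|\ge\eta$. By the area formula,
\begin{multline}\label{e:gain}
(1-C\eta)\cH^k(E_0)+(1+c\eta^2)(1-\sigma)^k\sum_{Q\in\mathcal T}F(L_Q)J(Da_Q)|Q|\\
+\frac12\sum_{Q\in\mathcal B}|Q|\le(1+\sigma)^km(R).
\end{multline}

\emph{Step 4: the new boxes.} Let $Q\in\mathcal T$. Tile the graph of $a_Q$ by cubes of side $\sigma\ell(Q)$, and consider the boxes centered on them. Since $C\delta\le\kappa\sigma$, \eqref{e:precise} shows that they cover $E(Q)$. The boxes that meet $E(Q)$ have total mass at most $(1+C\sigma)F(L_Q)J(Da_Q)|Q|$.

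Let $Q\in\mathcal B$. Use \eqref{e:label} for its parent, or $E\subseteq R$ if $Q=Q_0$. We see that $E(Q)$ has diameter at most $C\ell(Q)$ and lies within $C\sigma\ell(Q)$ of a $(k-1)$-plane. So it is covered by $C\sigma^{1-k}$ balls of radius $\sigma\ell(Q)$ centered on $E$. By hypothesis, the part of $E$ in each ball lies in a box of side $2\sigma\ell(Q)$. These boxes have total mass at most $C\sigma|Q|$.

Insert these bounds in \eqref{e:gain}. Since $\sigma=\eta^3$, the gain $c\eta^2$ absorbs the factors $1+C\sigma$, and \eqref{e:cover} follows.
\end{proof}

\subsection{Rectifiability and the Upper Bound}

Let $S$ be $(P,\delta)$-flat in $B_2$, let $x\in S$, and let $B_{2r}(x)\subseteq B_2$. The closure $E$ of $S\cap B_r(x)$ satisfies the hypothesis of Lemma \ref{l:cover}. Cover it by boxes of side $\sigma r$ parallel to $L_{x,r}$, of total mass $m_0\le(1+C\sigma)A\omega_kr^k$. Apply the lemma to each box, then to each resulting box, and so on.

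The boxes of generation $j$ have total mass at most $(1+c\eta^2)^{-j}m_0$. Each box satisfies $(\diam R)^k\le Cm(R)$, so the points of $E$ covered by every generation form an $\cH^k$-null set. The remaining points lie in the countably many sets $E_0$, so $E$ is rectifiable. Summing \eqref{e:cover} over all boxes gives $(1-C\eta)\cH^k(E)\le m_0$. Taking $\eta$ small in terms of $\eps$ proves Theorem \ref{t:main}(1).

\section{Proof of Theorem \ref{t:main}: Sharpness}

From now on, $s\in(0,1/100)$ is a small parameter and $C$ depends only on $n$.

\subsection{Trees of Patches}\label{ss:trees}

A \emph{patch} is a closed $k$-cube $D$ of side $\ell_D$, lying in an affine plane $\Lambda_D$ parallel to $L_D\in G$, together with:
\begin{itemize}
\item a number $0<r_D\le\ell_D/10$;
\item a smooth $s$-Lipschitz map $u_D:\Lambda_D\to L_D^\perp$, supported in the interior of $D$, with $|u_D|\le sr_D$.
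\end{itemize}
We write $\Gamma_D=\{p+u_D(p):p\in\Lambda_D\}$ and $N_D=B_{r_D}(D)\subset\R^n$. For $m=1,2$ we write $D^{(m)}$ for the set of points of $D$ at distance at least $mr_D$ from $\partial D$.

A \emph{tree} is a rooted tree of patches in which each $D$ has finitely many children $D'$, possibly none, subject to:
\begin{enumerate}
\item[(T1)] each $D'$ lies in the graph of $u_D$ over $D$, and $\diam D'\le sr_D$;
\item[(T2)] the sets $N_{D'}$ are pairwise disjoint, and $\Gamma_D\cap N_{D'}=\Lambda_{D'}\cap N_{D'}$.
\end{enumerate}
Given $p\in\Lambda_D$, move it to $p+u_D(p)$. If this point lies in a child $D'$, move it by $u_{D'}$, and continue in the same way. Since $r_{D'}\le sr_D$, the process converges uniformly to a continuous map $\Phi_D:\Lambda_D\to\R^n$. This map is the identity outside $D$, and
\begin{equation}\label{e:move}
|\Phi_D(p)-p|\le2sr_D.
\end{equation}
Let $S_D=\Phi_D(\Lambda_D)$. The \emph{surface of the tree} is the closed set $S=S_{D_0}$, where $D_0$ is the root.

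The set $S_D$ is obtained from $\Gamma_D$ by replacing each child $D'$ with $\Phi_{D'}(D')$, which is a compact subset of $N_{D'}\subseteq N_D$. By (T2) and induction,
\begin{equation}\label{e:local}
S\cap N_D=S_D\cap N_D\qquad\text{for every patch }D.
\end{equation}
For the same reason, the surface of a finite tree is a smooth submanifold.

\begin{lemma}\label{l:flat}
For each $x\in S$ and $r>0$ there is a patch $D$ such that $S=S_D$ in $B_{2r}(x)$, and such that $r_{D'}\le8r$ for every child $D'$ for which $D'\cup\Phi_{D'}(D')$ meets $B_{2r}(x)$.

If all the planes $L_D$ are within distance $t$ of $P$, then $S$ is $(P,t+Cs)$-Reifenberg.
\end{lemma}

\begin{proof}
If $B_{2r}(x)\subseteq N_D$, then $2r\le r_D$, so there are only finitely many such patches. Let $D$ be one of greatest generation, or the root if there is none. Then $S=S_D$ in $B_{2r}(x)$ by \eqref{e:local}. If $D'$ is a child as in the statement, then $B_{2r}(x)$ meets $B_{r_{D'}/2}(D')$. So $r_{D'}>8r$ would give $B_{2r}(x)\subseteq N_{D'}$, contrary to the choice of $D$.

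By \eqref{e:move}, each point of $S\cap B_r(x)$ is within $16sr$ of $\Gamma_D$, and each point of $\Gamma_D\cap B_{3r/2}(x)$ is within $16sr$ of $S$. Since $\Gamma_D$ is an $s$-Lipschitz graph over $\Lambda_D$, the plane $x+L_D$ approximates $S$ in $B_r(x)$ from both sides with error $Csr$. Replacing $L_D$ by a nearest plane of $P$ adds at most $tr$.
\end{proof}

We use two basic operations.

\smallskip
\emph{Filling faces.} A \emph{face} of $D$ is the graph of $u_D$ over an open subset of $D$ on which $u_D$ is affine. Suppose we are given finitely many disjoint faces and $\sigma\in(0,1/10]$. Then we can choose children in these faces which cover all but a fraction $C\sigma$ of each. They can be given a common, arbitrarily small side $\ell'$, with $r_{D'}=\sigma\ell'$ and with prescribed edge directions. To do so, fix a compact subset of each face of almost full measure. Take the cubes that meet it in a fine grid of mesh $(1+2\sigma)\ell'$, and shrink them about their centers to side $\ell'$.

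\smallskip
\emph{Sawteeth.} Let $e\in L_D$ and $\nu\in L_D^\perp$ be unit vectors, and let $L(t)$ be the corresponding rotation with $L(0)=L_D$. Let $a,b$ be acute angles with $\sin a,\sin b\le s/4$. Let $h$ be a sawtooth function of period $\mu\le r_D/2$, with minimum $0$ and slopes $\tan a$ and $-\tan b$. Smooth its corners on intervals as short as we please. Let $\chi_D$ be a cutoff supported in the interior of $D$, equal to $1$ on $D^{(1)}$, with $|\nabla\chi_D|\le2/r_D$. Put
\begin{equation}\label{e:saw}
u_D(p)=\chi_D(p)\,h(p\cdot e)\,\nu.
\end{equation}
Then $\Lip u_D\le2\max(\tan a,\tan b)\le s$ and $|u_D|\le s\mu$. The faces over $D^{(1)}$ are parallel to $L(a)$ and $L(-b)$. Their total areas are at least $(1-Cr_D/\ell_D)\,w_\pm|D|$, where
\begin{equation}\label{e:weights}
w_+=\frac{\sin b}{\sin(a+b)},\qquad w_-=\frac{\sin a}{\sin(a+b)}.
\end{equation}

\subsection{Laminates}

With $a,b$ as above, a \emph{splitting} replaces $L(0)$ by the two planes $L(a)$ and $L(-b)$, with the weights \eqref{e:weights}. A \emph{laminate} in $U\subseteq G$ is a finite binary tree of splittings, all of whose planes lie in $U$. The weight of a leaf is the product of the weights along its branch. The \emph{total weight} is the sum of the weights of the leaves. We allow the trivial laminate, which has total weight $1$.

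Laminates can be realized by trees. Suppose a laminate starts at $L_D$, and take $r_D=\sigma\ell_D$. Put a sawtooth on $D$ for the first splitting, fill its faces using the same $\sigma$, and repeat on the children. Put $u=0$ on the terminal patches. We get a finite tree whose planes are those of the laminate. If the laminate has depth $N$, then the terminal patches belonging to a leaf of weight $w$ have total area at least
\begin{equation}\label{e:realize}
(1-C\sigma)^N\,w\,|D|.
\end{equation}

\begin{lemma}\label{l:dual}
Let $U\supseteq P$ be open. If every laminate in $U$ has total weight at most $A$, then $A(P)\le A$.
\end{lemma}

\begin{proof}
Let $w(L)$ be the supremum of the total weights of laminates in $U$ starting at $L$. Then $1\le w\le A$. Also $w$ is lower semicontinuous, since a laminate in $U$ can be moved by any orthogonal map close to the identity. Starting with a symmetric splitting shows that
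\begin{equation}\label{e:midpoint}
w(L(a))+w(L(-a))\le2\cos a\;w(L(0))
\end{equation}
whenever $a$ is small and the three planes lie in $U$.

Let $F(L)=\int_{SO(n)}w(gL)\chi(g)\,dg$, where $\chi$ is a smooth probability density supported near the identity. On a neighborhood of $P$, the function $F$ is smooth and $1\le F\le A$. It satisfies \eqref{e:midpoint}, because orthogonal maps take rotations to rotations. Expanding to second order in $a$ gives \eqref{e:super}.
\end{proof}

\subsection{Large Measure and Large Dimension}

Let $U$ be the open $\delta/4$-neighborhood of $P$, and choose $s$ much smaller than $\delta$. All planes used below lie within $\delta/4+s$ of $P$. So by Lemma \ref{l:flat}, all the surfaces we construct are $(P,\delta)$-Reifenberg.

\begin{proof}[Proof of Theorem \ref{t:main}(2)]
By Lemma \ref{l:dual} there is a laminate in $U$ of total weight greater than $A$. Let it start at $L$. Take a root cube $D_0\subset L$ containing $L\cap B_1$, with $u_{D_0}=0$. Fill the face $(L\cap B_{1-\sigma})\setminus\{0\}$ with children so small that $N_{D'}\subset B_1$, and realize the laminate on each child. Then $0\in S$, and the terminal patches are disjoint subsets of $S\cap B_1$. By \eqref{e:realize}, their total area exceeds $A\omega_k$ if $\sigma$ is small.
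\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}(3)]
We first find a laminate that returns to its starting plane with weight greater than one. Call $L,L'$ \emph{adjacent} if $d(L,L')\le s/4$. In that case we can pass from $L$ to $L'$ by at most $k$ rotations, one for each principal angle. Use a symmetric splitting at each step, which has weights $1/(2\cos a)\ge1/2$. This gives a laminate starting at $L$ in which $L'$ is a leaf of weight at least $2^{-k}$. All its planes are within $s/4$ of $L$.

Cover $G$ by $m$ sets of diameter at most $s/4$. In any laminate in $U$, each leaf is joined to the root by a chain of adjacent planes of $U$. A shortest such chain meets each of the $m$ sets at most twice, so it has at most $2m$ members. Hence we can extend the laminate at every leaf so that at least a fraction $2^{-2mk}$ of its weight returns to the root plane.

By Lemma \ref{l:dual}, the total weights of laminates in $U$ are unbounded. So some extended laminate, starting at a plane $L$, has weight greater than $2$ on the leaves equal to $L$. Realize it on a cube $D_0\subset L$, with $\sigma$ small. Give the terminal patches $D_1,\dots,D_M$ parallel to $L$ the same edge directions as $D_0$. Then $D_i=\psi_i(D_0)$ for homotheties $\psi_i$ of ratios $\lambda_i<1$, and $\sum\lambda_i^k>1$ by \eqref{e:realize}.

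Since $r_D/\ell_D=\sigma$ throughout, we may replace each terminal patch $D_i$ by the image of the whole tree under $\psi_i$, and repeat this indefinitely. The surface $S$ of the resulting tree contains the attractor of $\{\psi_i\}$, by \eqref{e:move}. The sets $\psi_i(N_{D_0})=N_{D_i}$ are disjoint subsets of $N_{D_0}$, so the open set condition holds. By the Moran--Hutchinson theorem \cite{Hu}, the dimension $d$ of the attractor solves $\sum\lambda_i^d=1$. Hence $d>k$. A dilation places the attractor in $B_1$.
\end{proof}

\section{Proof of Theorem \ref{t:bilip}}

We repeatedly leave out small holes and corrugate the rest of the surface. Holes of relative radius $\rho$ remove a fraction of order $\rho^k$ of the area still under construction. This pays for corrugations that increase lengths by a small multiple of $\rho^k$. In $\R^k$, however, avoiding the holes costs only $O(\rho^{k+1})$.

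\subsection{The Construction}

Let $s$ be small in terms of $n$ and $\delta$, and set
\[
\rho_i=\tfrac1{10}\,i^{-1/k},\qquad\tau_i=s^2\rho_i^{k/2}\qquad(i\ge1).
\]
Then
\begin{equation}\label{e:sums}
\sum_i\rho_i^k=\infty,\qquad\sum_i\tau_i^2=\infty,\qquad\sum_i\rho_i^{k+1}<\infty.
\end{equation}
We build an infinite tree whose root lies in a plane of $P$. Its generations are grouped in consecutive \emph{cycles} $i=1,2,\dots$. Each cycle consists of one \emph{hole generation} followed by $k$ \emph{sawtooth generations}. For a patch $D$ of generation $j\ge0$, put
\[
\eps_D=2^{-j}s,\qquad l_D=\eps_Dr_D,\qquad\mu_D=\eps_Dl_D.
\]
We now choose $u_D$, with $|u_D|\le s\mu_D$, and a set $W_D\subseteq D^{(1)}$ over which the children will lie. Let $D$ belong to cycle $i$.

\smallskip
\emph{Sawtooth generations.} Let $W_D=D^{(1)}$. Each patch of the first sawtooth generation of a cycle chooses an orthonormal basis $e_1,\dots,e_k$ of its plane. In the $m$th sawtooth generation we use \eqref{e:saw} with $e=e_m$, $a=b=\tau_i$ and period $\mu_D$. The children inherit the basis, with $e_m$ replaced by $\cos\tau_i\,e_m\pm\sin\tau_i\,\nu$.

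In case (b), $\nu$ is either unit normal. In case (a), let $\omega$ be the K\"ahler form and let $e'$ be the other basis vector. Since $L_D^\perp$ has dimension two, we can choose $\nu$ with $\omega[\nu,e']=0$. The children then satisfy
\begin{equation}\label{e:neutral}
|\omega[L_{D'}]|=\cos\tau_i\;|\omega[L_D]|.
\end{equation}

Let $D_1,\dots,D_{k+1}$ be successive patches on a branch, with $D_1$ in the first sawtooth generation of cycle $i$. Let $\pi_m$ be the orthogonal projection onto $L_{D_m}$. For $m\le k$, it maps the basis of $D_{m+1}$ to that of $D_m$, except that the $m$th vector is multiplied by $\cos\tau_i$. Hence
\begin{equation}\label{e:contract}
\|\pi_1\pi_2\cdots\pi_{k+1}\|=\cos\tau_i.
\end{equation}

\emph{Hole generations.} Identify $\Lambda_D$ isometrically with $\R^k$, and let
\[
W_D=\{p\in D^{(1)}:\dist(p,\mu_D\Z^k)>\rho_i\mu_D\}.
\]
In case (b) take $u_D=0$.

In case (a) we use the holes to move the rest of the surface closer to being complex. Define the K\"ahler angle $\vartheta(L)\in[0,\pi/2]$ by $\cos\vartheta(L)=|\omega[L]|$. Suppose inductively that $\vartheta=\vartheta(L_D)\le s$. There are orthonormal coordinates $x_1,x_2$ on $L_D$ and $y_1,y_2$ on $L_D^\perp$ in which
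\[
\omega=\cos\vartheta\,(dx_1\wedge dx_2-dy_1\wedge dy_2)+\sin\vartheta\,(dx_1\wedge dy_2-dx_2\wedge dy_1).
\]
To get this, orient $L_D$ so that $\omega[L_D]\ge0$, orient $L_D^\perp$ so that $\omega$ is anti-self-dual, and rotate $y_1,y_2$. We use $x_1,x_2$ for the identification of $\Lambda_D$ with $\R^2$. For a symmetric $2\times2$ matrix $X$ we have $J(X)=|\det(I+\sqrt{-1}X)|$. So, as for the Lagrangian phase in \cite{HL}, the graph of $X$ satisfies
\begin{equation}\label{e:phase}
\omega[(L_D)_X]=\frac{\cos\vartheta\,(1-\det X)+\sin\vartheta\,\operatorname{tr}X}{\sqrt{(1-\det X)^2+(\operatorname{tr}X)^2}}
=\cos\Big(\vartheta-\arctan\frac{\operatorname{tr}X}{1-\det X}\Big)
\end{equation}
when $\det X<1$.

Let $\mathcal G$ be the $\Z^2$-periodic Green function, with $\Delta\mathcal G=1$ off $\Z^2$. It satisfies $|\nabla^m\mathcal G|\le C\dist(\cdot,\Z^2)^{-m}$ for $m=1,2$. Let $\zeta$ be a periodic cutoff which vanishes within $\rho_i/2$ of $\Z^2$, equals $1$ at distance at least $\rho_i$ from $\Z^2$, and has $|\nabla\zeta|\le C/\rho_i$. Put
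\[
c_i=s^2\rho_i^2,\qquad u(p)=c_i\,\mu_D\,\chi_D(p)\,(\zeta\nabla\mathcal G)(p/\mu_D).
\]
Then $\Lip u\le Cs^2$ and $|u|\le Cs^2\mu_D$. On $W_D$ the matrix $Du$ is symmetric with trace $c_i$. So the arctangent in \eqref{e:phase} lies in $[c_i/2,2c_i]$. The tangent planes over $W_D$ therefore have K\"ahler angle at most $\max(s-c_i/2,\,2c_i)=s-c_i/2$.

To create faces, take a fine grid of squares $Q$ inside $W_D$. On each square replace $u$ by $u+\chi_Q(a_Q-u)$. Here $a_Q$ is the tangent affine map at the center of $Q$, and $\chi_Q$ is a rescaled copy of a fixed cutoff equal to $1$ on most of the square. The change tends to zero in $C^1$ with the mesh. Call the result $u_D$. Its faces cover as much of the graph over $W_D$ as we like, and have K\"ahler angle at most $s-c_i/2$.

By \eqref{e:neutral}, the patches of the next two generations after these children satisfy
\[
|\omega[L]|\ge\cos(s-c_i/2)-\tau_i^2\ge\cos s+\frac{sc_i}5-s^2c_i\ge\cos s.
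\]
This closes the induction. In case (a), all patches thus have K\"ahler angle at most $s$, so their planes are within $s$ of $P$.

\smallskip
\emph{The children.} In every generation we fill the faces over $W_D$ with children of diameter at most $s\eps_D\mu_D$. By \eqref{e:move},
\begin{equation}\label{e:small}
|\Phi_D(p)-p-u_D(p)|\le\eps_D\mu_D,\qquad|\Phi_D(p)-p|\le\mu_D.
\end{equation}
We also require the leftover set to have small Hausdorff content:
\begin{equation}\label{e:Z}
\cH^k_\infty(Z_D)\le(\eps_D^3\mu_D)^k,\qquad\text{where }Z_D=\Phi_D(W_D)\setminus\bigcup_{D'}\Phi_{D'}\big(D'^{(2)}\big).
\end{equation}
This can be arranged independently of all later choices. Indeed, $Z_D$ is covered by two sets. The first is the part of the graph over $W_D$ outside the children, whose area we can make as small as we like. The second is the union of the $3r_{D'}$-neighborhoods of the boundaries $\partial D'$. Its content is at most $C\sigma|D|$, where the filling parameter $\sigma=r_{D'}/\ell_{D'}$ is at our disposal.

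\smallskip
Let $S$ be the surface of this tree. Let $M_j$ be the smooth surface obtained by deleting all generations after the $j$th. Then $M_j\to S$ in Hausdorff distance, and by Lemma \ref{l:flat} all these surfaces are $(P,Cs)$-Reifenberg. Along an infinite branch the sets $N_D$ shrink to a point of $S$, which we take as the origin.

\subsection{Volume Control}

In case (a), $A(P)=1$ by \eqref{e:calib}. So \eqref{e:density} holds for $S$ and for $M_j$ by Theorem \ref{t:main}(1), if $s$ is small. In case (b) we argue directly, and the argument applies equally to the truncated trees.

We first claim that, for every patch $D$,
\begin{equation}\label{e:area}
\cH^k(\Phi_D(D))\le(1+Cs^4)|D|.
\end{equation}
Follow the total area of the descendants of $D$. A hole generation in cycle $i$ multiplies it by at most $1-c_0\rho_i^k$, with $c_0=c_0(k)>0$. A sawtooth generation multiplies it by at most $1+C\tau_i^2=1+Cs^4\rho_i^k$. So its values $b_i$ at the beginnings of the cycles after $D$ satisfy
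\[
b_{i+1}\le\big(1-\tfrac{c_0}2\rho_i^k\big)\,b_i,
\]
and the first of them is at most $2|D|$. Hence $b_i\to0$ by \eqref{e:sums}, and $\sum b_i\rho_i^k\le C|D|$ by telescoping.

Since $\diam\Phi_{D'}(D')\le C\ell_{D'}$ and $b_i\to0$, the points of $\Phi_D(D)$ belonging to infinitely many generations form an $\cH^k$-null set. The other points lie on the graphs over the patches, outside their children. The measure of this part is at most $|D|$ plus the area added by all the sawteeth. The added area is at most $Cs^4|D|+C\sum b_i\tau_i^2\le Cs^4|D|$. This proves \eqref{e:area}.

Now let $x\in S$ and $r>0$, and take $D$ from Lemma \ref{l:flat}. Each child $D'$ for which $\Phi_{D'}(D')$ meets $B_r(x)$ has $r_{D'}\le8r$. Let $M$ be obtained from $\Gamma_D$ by replacing these children with the graphs over them. The natural map $\Gamma_D\to M$ moves points by at most $8sr$ and has Jacobian at most $1+Cs^2$. The children of these $D'$ have diameter at most $8sr$ by (T1). Applying \eqref{e:area} to them gives
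\begin{align*}
\cH^k(S\cap B_r(x))&\le(1+Cs^4)\,\cH^k\big(M\cap B_{(1+Cs)r}(x)\big)\\
&\le(1+Cs^2)\,\cH^k\big(\Gamma_D\cap B_{(1+Cs)r}(x)\big)\le(1+Cs)\,\omega_kr^k.
\end{align*}
This proves \eqref{e:density}.

\subsection{Avoiding Holes in Euclidean Space}

Let $g$ be a map into $\R^n$, defined on a segment $I=[p,q]\subset\R^k$. Its \emph{stretch} on $I$ is
\[
\lambda(I)=\frac{|g(p)-g(q)|}{|p-q|}.
\]
We write $|I|$ for the length of $I$. The next lemma is our form of Bishop's observation.

\begin{lemma}\label{l:detour}
Let $k\ge2$, let $\mathcal Z\subset\R^k$ be $d$-separated, and let $0<\varrho\le1/100$. Let $|I|\ge10d$, and let $g$ be $K$-Lipschitz on $B_{2d}(I)$. Then there is a segment $I'\subset B_{2d}(I)$ with $|I'|\ge d/5$, $\dist(I',\mathcal Z)\ge\varrho d$ and
\[
\lambda(I')\ge\lambda(I)-CK\big(\varrho^{k+1}+d/|I|\big).
\]
\end{lemma}

\begin{proof}
Scale so that $d=1$. Consider the translates $I+v$ with $v\perp I$ and $|v|\le1$. Say that $z\in\mathcal Z$ is \emph{hit} if $\dist(z,I+v)<\varrho$. At most $C|I|$ points can ever be hit, and each is hit for at most a fraction $\varrho^{k-1}$ of the vectors $v$. Fix $v$ for which at most $C\varrho^{k-1}|I|$ points are hit.

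For each hit point $z$, let $z'$ be the nearest point of $I+v$. The points $z'$ are $(1-2\varrho)$-separated. So we can shorten $I+v$ by at most $1$ at each end, to get endpoints at distance at least $2/5$ from all of them. Fix a unit vector $e\perp I$. For each $z'$ on the shortened segment, replace the subsegment of length $2/5$ centered at $z'$ by the two segments joining its ends to $z'+4\varrho e$.

Each such detour adds at most $80\varrho^2$ to the length. Its points are at distance between $3\varrho$ and $1/5$ from $z'$, and hence at distance at least $\varrho$ from $\mathcal Z$. The remaining straight pieces are also at distance at least $\varrho$ from $\mathcal Z$.

We have obtained a polygonal path in $B_2(I)$ with sides of length at least $1/5$ and total length at most $(1+C\varrho^{k+1})|I|$. The images of its endpoints are at least $\lambda(I)|I|-4K$ apart. By the triangle inequality, one of its sides has the required stretch.
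\end{proof}

\subsection{Growth of the Stretch}

Suppose that a neighborhood of $0$ in $S$ has a bi-Lipschitz embedding into $\R^k$. By Reifenberg's theorem, $S$ is a topological $k$-manifold. So by invariance of domain there is a $K$-bi-Lipschitz map $g$ from an open set $V\subseteq\R^k$ onto a neighborhood of $0$ in $S$.

Choose a patch $D_*$ in a hole generation with $S\cap N_{D_*}\subseteq g(V)$. We consider only $D_*$ and its descendants. We take the generation of $D_*$ so large that, for all these patches, $\rho_i$ and $\eps_D/\rho_i$ are as small as we need in terms of $K$. Constants $C_K$ depend only on $n$ and $K$. For a linear map $T$ of $\R^n$ with $\|T\|\le1$, let $\lambda_T$ denote the stretch of $T\circ g$.

Call a segment $I$ \emph{$D$-good} if $l_D\le|I|\le2l_D$ and its midpoint $z$ satisfies $g(z)\in\Phi_D(D^{(2)})$. Such segments exist, and they satisfy
\begin{equation}\label{e:inside}
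B_{|I|}(I)\subseteq V,\qquad g\big(B_{|I|}(I)\big)\subseteq\Phi_D(D^{(1)}).
\end{equation}
Indeed, the compact set $S\cap\overline B_{r_D/4}(g(z))$ lies in $g(V)$, so $V$ contains $B_{r_D/4K}(z)\supseteq B_{|I|}(I)$. The same compact set lies in $\Phi_D(D^{(1)})$, by \eqref{e:local} and \eqref{e:small}.

In particular $g(I)$ lies within $\mu_D=\eps_Dl_D$ of $\Lambda_D$. So for $D$-good $I$,
\begin{equation}\label{e:project}
\lambda_{T\pi_{L_D}}(I)\ge\lambda_T(I)-2\eps_D.
\end{equation}

\begin{lemma}\label{l:descend}
Let $I$ be a segment with $|I|\ge\eps_D\mu_D$, whose $\eps_D\mu_D$-neighborhood lies in $V$ and is mapped into $\Phi_D(W_D)$. Then there are a child $D'$ and a $D'$-good segment $I'$ with $\lambda_T(I')\ge\lambda_T(I)-C_K\eps_D$.
\end{lemma}

\begin{proof}
All children have the same value of $l_{D'}$, and it is less than $|I|$. Cut $I$ into $N$ equal pieces $I_m$ with lengths in $[l_{D'},2l_{D'}]$. Consider translations $v$ with $|v|<\eps_D^2\mu_D$. They satisfy $\lambda_T(I+v)\ge\lambda_T(I)-2K\eps_D$.

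The piece $I_m+v$ is good for some child unless its midpoint lies in $g^{-1}(Z_D)$. By \eqref{e:Z}, this set has measure at most $C_K(\eps_D^3\mu_D)^k$. So each piece fails for at most a fraction $C_K\eps_D$ of the vectors $v$. Fix $v$ for which at most $C_K\eps_DN$ pieces fail. Now
\[
\lambda_T(I+v)\le\frac1N\sum_m\lambda_T(I_m+v),
\]
and each term is at most $K$. Hence some good piece has the required stretch.
\end{proof}

We follow the stretch through cycle $i$. Let $D$ be a patch in its hole generation, and let $I$ be $D$-good. Write $\eps=\eps_D$, $\mu=\mu_D$ and $\rho=\rho_i$.

\smallskip
\emph{The hole generation.} Let $\mathcal Z=g^{-1}\big(\Phi_D(D\cap\mu\Z^k)\big)$. By \eqref{e:small}, this set is $d$-separated with $d=\mu/2K$. Suppose $z\in B_{|I|}(I)$ and $g(z)\notin\Phi_D(W_D)$. By \eqref{e:inside}, $g(z)=\Phi_D(p)$ for some $p$ within $\rho\mu$ of a lattice point $q\in D$. Then \eqref{e:small} gives $|g(z)-\Phi_D(q)|\le3\rho\mu$, so $\dist(z,\mathcal Z)\le3K\rho\mu$.

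Apply Lemma \ref{l:detour} with $\varrho=8K^2\rho$, noting that $\varrho d=4K\rho\mu$ and $d/|I|\le\eps$. By the previous paragraph, the resulting segment satisfies the hypotheses of Lemma \ref{l:descend}. We obtain a child $D_1$ and a $D_1$-good segment $I_1$ with
\begin{equation}\label{e:loss}
\lambda(I_1)\ge\lambda(I)-C_K\big(\rho_i^{k+1}+\eps\big).
\end{equation}

\emph{The sawtooth generations.} Here the sets $W$ have no holes, so by \eqref{e:inside} Lemma \ref{l:descend} applies to every good segment. Given a $D_m$-good segment $I_m$, put $T_m=\pi_1\cdots\pi_m$ as in \eqref{e:contract}, with $T_0$ the identity. By \eqref{e:project},
\[
\lambda_{T_m}(I_m)\ge\lambda_{T_{m-1}}(I_m)-2\eps.
\]
For $m\le k$, Lemma \ref{l:descend} gives a child $D_{m+1}$ and a $D_{m+1}$-good segment $I_{m+1}$ with
\[
\lambda_{T_m}(I_{m+1})\ge\lambda_{T_m}(I_m)-C_K\eps.
\]
Combining these inequalities with \eqref{e:contract} yields
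\[
\cos\tau_i\;\lambda(I_{k+1})\ge\lambda_{T_{k+1}}(I_{k+1})\ge\lambda(I_1)-C_K\eps.
\]
Since $\lambda(I_{k+1})\ge1/K$ and $1-\cos\tau_i\ge\tau_i^2/4$, this and \eqref{e:loss} give
\begin{equation}\label{e:growth}
\lambda(I_{k+1})\ge\lambda(I)+\frac{\tau_i^2}{4K}-C_K\big(\rho_i^{k+1}+\eps\big).
\end{equation}

The patch $D_{k+1}$ lies in the hole generation of cycle $i+1$, so we can iterate, starting from $D_*$. The gains in \eqref{e:growth} have infinite sum, by \eqref{e:sums}. The losses are summable, by \eqref{e:sums} and the geometric decay of $\eps_D$. So the stretch becomes larger than $K$, a contradiction.

Finally, suppose that infinitely many $M_j$ were images of $K$-bi-Lipschitz maps $g_j:\R^k\to M_j$, for one value of $K$. After translations in $\R^k$ we may assume that $g_j(0)$ is a fixed point common to all the $M_j$. By Arzel\`a--Ascoli, a subsequence converges to a bi-Lipschitz map of $\R^k$ onto $S$, which we have just excluded. This completes the proof of Theorem \ref{t:bilip}. \qed

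\end{document}
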